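\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A necessary and sufficient condition for long-range order\\ in the random-field Ising model on the Dyson hierarchical lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which ferromagnetic Dyson hierarchical models remain ordered in a random field. The couplings are arbitrary, and the fields have any nondegenerate symmetric law, with no moment assumption. Let $K_p$ be the total coupling of a block of $2^p$ spins to its exterior. We prove that order occurs at some nonzero field strength if and only if $\sum_p\exp(-cK_p^2/2^p)<\infty$ for some $c>0$. In that case a sufficiently weak field preserves the order at every temperature below the critical temperature of the pure model. The borderline interaction is $J(r)\sim r^{-3/2}(\log\log r)^{1/2}$, and its magnetization is discontinuous. The same series decides the existence of order in translation-invariant chains with regularly decaying couplings.
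\end{abstract}

\noindent\textbf{Keywords:} random-field Ising model, Dyson hierarchical lattice, Imry--Ma argument, Thouless effect

\section{Introduction}

Dyson \cite{D69} used a hierarchical model to prove that the Ising chain with couplings $J(r)=r^{-\alpha}$ orders for $1<\alpha<2$. He later located the threshold of the hierarchical model itself \cite{D71}. It lies at $J(r)\sim r^{-2}\log\log r$, where the magnetization has a jump of the kind predicted by Thouless \cite{Th}. For the inverse-square chain, order and the jump were proved in Refs.~\cite{FS} and \cite{ACCN}, respectively. Wang, Li, Chen and Yao \cite{WLCY} recently gave a necessary and sufficient condition for general chains without a field.

In a random field, the Imry--Ma argument \cite{IM} moves the threshold exponent to $3/2$. For the chain, Aizenman and Wehr \cite{AW} excluded order for $\alpha\ge3/2$. Cassandro, Orlandi and Picco \cite{COP} proved order in part of the interval $1<\alpha<3/2$, and Ding, Huang and Maia \cite{DHM} covered the whole interval for weak Gaussian fields at low temperature.

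For the hierarchical lattice, Okuyama and Ohzeki \cite{OO} proved order for $1<\alpha<3/2$, for weak Gaussian or Bernoulli fields at sufficiently low temperature. Their work is the closest to ours. It leaves open the exact threshold, the behavior at the threshold, and the rest of the low-temperature phase. For level couplings $b_p=2^{p/2}a_p$, the series in their proof requires $\sum_p p/a_p<\infty$.

Here we show that the true threshold is $a_p\asymp\sqrt{\log p}$. This is a special case of a criterion that applies to every coupling sequence and every symmetric field law, and that includes zero temperature. When the criterion holds, order persists throughout the low-temperature phase, as Ding, Liu and Xia \cite{DLX} showed for the nearest-neighbor model on $\mathbb Z^3$. We also prove a Thouless effect at the threshold, and we extend the criterion to chains, which settles the marginal window between Refs.~\cite{AW} and \cite{DHM}.

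Several ingredients are borrowed. The use of convexity in the couplings is Dyson's, and its combination with concentration inequalities is due to Ref.~\cite{OO}. Reversing spins and fields together is the device of Ding and Zhuang \cite{DZ}, and scale-by-scale control of rare bad fields goes back to Bricmont and Kupiainen \cite{BK}. The proof of absence of order builds on the free-energy difference of Ref.~\cite{AW} and on the use of rare field fluctuations by Aizenman and Peled \cite{AP}. The main new step is a recursion for the magnetization of a block in a small fraction of its boundary field. Its loss per level is the \emph{probability} of a large free-energy fluctuation, whereas the loss in Ref.~\cite{OO} is the \emph{size} of a typical one.

Section 2 states the results. Sections 3, 4 and 5 prove the criterion, the discontinuity and the result for chains. Section 6 discusses what remains open.

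\section{Model and results}

The sites are $V=\{0,1,2,\dots\}$, and a block of level $p$ is an interval $[j2^p,(j+1)2^p)$. We write $B_p=[0,2^p)$, $B_p'=[2^p,2^{p+1})$, $S_B=\sum_{x\in B}\sigma_x$ and $m_B=S_B/|B|$, where $\sigma_x=\pm1$. Let $b_p\ge0$ satisfy $\sum_p2^{-p}b_p<\infty$. We assume that infinitely many $b_p$ are nonzero, since otherwise the system splits into finite independent blocks. The Hamiltonian on $B_N$ is
\begin{equation}
H_N=-\sum_{p=1}^N b_p\sum_{B\subset B_N\text{ of level }p}m_B^2-h\sum_{x\in B_N}h_x\sigma_x .
\end{equation}
The $h_x$ are i.i.d., symmetric, and not almost surely zero. The model of Ref.~\cite{OO} has $b_p=2^{(2-\alpha)p}$. At $\beta=\infty$, a finite-volume Gibbs measure means its limit as $\beta\to\infty$. As in Ref.~\cite{OO}, we set
\begin{equation}
f_N=\E\av{m_{B_N}^2}_N,\qquad m^2(\beta,h)=\liminf_{N\to\infty}f_N ,
\end{equation}
where $\av{\cdot}_N$ is the thermal average for $H_N$.

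The infinite system has the pair energy $-\sum_{x<y}J_{xy}\sigma_x\sigma_y$, with $J_{xy}=J_d=2\sum_{q\ge d}4^{-q}b_q$ and $d$ the level of the smallest block containing $x$ and $y$. The pair couplings of $H_N$ are $J_d-J_{N+1}$. Let $\av{\cdot}^\pm_\Lambda$ be the Gibbs measure for the couplings $J_{xy}$ in a finite set $\Lambda$ with $\pm$ boundary condition. The spontaneous magnetization and the critical point of the pure model are
\begin{equation}
M(\beta,h)=\lim_{\Lambda\uparrow V}\E\av{\sigma_0}^+_\Lambda,\qquad \beta_c=\inf\{\beta:M(\beta,0)>0\}.
\end{equation}
The limit exists by the FKG inequality. Finally, let
\begin{equation}\label{K}
K_p=\sum_{x\in B_p,\,y\notin B_p}J_{xy},\qquad T_p=2^{-p}K_p,\qquad\Gamma=K_0 .
\end{equation}
Thus $T_p$ is the field exerted on $B_p$ by the plus boundary condition, and $T_p\downarrow0$. The number $K_p$ lies between $\sum_{q>p}2^{p-q}b_q$ and twice this sum. Our criterion is
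\begin{equation}\label{C}
\sum_{p\ge0}\exp\bigl(-cK_p^2/2^p\bigr)<\infty\quad\text{for some }c>0. \tag{C}
\end{equation}

\begin{theorem}\label{main}
(i) If \eqref{C} fails, then $M(\beta,h)=0$ and $f_N\to0$ for all $h>0$ and $0<\beta\le\infty$.

(ii) If \eqref{C} holds, then $M(\beta,0)\to1$ as $\beta\to\infty$, so that $\beta_c<\infty$. Moreover, for all $\beta_c<\beta'<\beta_0<\infty$,
\begin{equation}\label{Mbound}
\liminf_{h\downarrow0}\ \inf_{\beta_0\le\beta\le\infty}M(\beta,h)\ge M(\beta',0)^2>0 .
\end{equation}
If also $\inf_pb_{p+1}/K_p>0$, then
\begin{equation}\label{mbound}
\liminf_{h\downarrow0}\ \inf_{\beta_0\le\beta\le\infty}m^2(\beta,h)\ge M(\beta',0)^4>0 .
\end{equation}
\end{theorem}

In the following two families $K_p\asymp b_{p+1}$, so order may be measured by either $M$ or $m^2$.

\begin{corollary}
For $b_p=2^{(2-\alpha)p}$ with $\alpha>1$, order occurs at some $h>0$ if and only if $\alpha<3/2$. For $b_p=2^{p/2}(\log(p+1))^\gamma$, it occurs if and only if $\gamma\ge1/2$. In the ordered cases it occurs at every $\beta\in(\beta_c,\infty]$ for all sufficiently small $h$.
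\end{corollary}

\begin{remark}
The temperature range is optimal, apart from $\beta_c$ itself. Indeed, the influence of the boundary on a spin is largest in zero field \cite[Theorem 1.1]{DSS}, so $M(\beta,h)\le M(\beta,0)$. Some extra hypothesis is needed for \eqref{mbound}: if $b_N=0$ then $f_N=f_{N-1}/2$, so arbitrarily long gaps in $(b_p)$ force $m^2=0$ even at $h=0$.
\end{remark}

\begin{theorem}\label{jump}
Suppose that $\lambda=\limsup_pK_p^2/(2^p\log p)<\infty$. For $\beta<\infty$ and $h>0$, either $M(\beta,h)=0$ or
\begin{equation}\label{chi}
16\sqrt\lambda\,M(\beta,h)\ge\chi,\qquad\text{where}\quad \chi=\frac{\E\min(h|h_0|,\Gamma)}{\cosh^2(2\beta\Gamma)}>0 .
\end{equation}
\end{theorem}

Consider the borderline model $\gamma=1/2$ at a small fixed $h>0$. Then $M=0$ at high temperature by Dobrushin's uniqueness theorem, and $M>0$ at low temperature. As a decreasing limit of continuous functions, $M$ is upper semicontinuous in $\beta$. Hence it jumps to a positive value at $\inf\{\beta:M(\beta,h)>0\}$.

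For the chain we take $V=\mathbb Z$ and $J_{xy}=J(|x-y|)>0$. We define $M$, $K_p$ and $\Gamma$ as above, and $f_N$ with free boundary condition on $B_N$. We assume that, for some $C_0$ and $1<\alpha_1\le\alpha_2<2$,
\begin{equation}\label{reg}
C_0^{-1}(r/r')^{\alpha_2}\le J(r')/J(r)\le C_0(r/r')^{\alpha_1}\qquad(1\le r\le r').
\end{equation}
This includes every regularly varying $J$ with index in $(-2,-1)$.

\begin{theorem}\label{chain}
Consider a chain satisfying \eqref{reg}. If \eqref{C} fails, then $M=0$ and $f_N\to0$ for all $h>0$ and $0<\beta\le\infty$. If \eqref{C} holds, then $M$ and $m^2$ tend to $1$ as $(1/\beta,h)\to(0,0)$. In particular, $J(r)=r^{-3/2}(\log\log(r+e^e))^\gamma$ orders at some $h>0$ if and only if $\gamma\ge1/2$.
\end{theorem}

\section{Proof of Theorem \ref{main}}

We use the FKG inequality freely, and the GKS inequalities only at $h=0$; see Ref.~\cite{FV}. Unless stated otherwise, $\beta<\infty$. Stochastic dominations, and finite-volume bounds that are uniform in large $\beta$, pass to $\beta=\infty$. Sections 3.1 and 3.3 apply to the chain as well.

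\subsection{Preliminary estimates}

Put $\xi_x=hh_x$ and $s^2=\E\min(\xi_0^2,\Gamma^2)$. Then $s\le\Gamma$, and $s\to0$ as $h\to0$. For a function $U$ of $n$ spins, define
\[
F(U)=\frac1\beta\log\sum_\sigma e^{\beta(U(\sigma)+\sum_x\xi_x\sigma_x)}-\sum_x\psi(\xi_x),\qquad\psi(u)=\frac1\beta\log(2\cosh\beta u),
\]
and let $\av\cdot_U$ be the corresponding thermal average. The subtraction ensures $|F(U)|\le\max|U|$. The Gibbs--Bogoliubov inequality reads
\begin{equation}\label{GB}
\av{U'-U}_U\le F(U')-F(U)\le\av{U'-U}_{U'} .
\end{equation}
We call $U$ \emph{admissible} if reversing one spin changes it by at most $2\Gamma$. In that case, as functions of $\xi_x$,
\begin{equation}\label{cav}
F(U)=\text{const}+\psi(\xi_x+w_x)-\psi(\xi_x),\qquad\av{\sigma_x}_U=\tanh\beta(\xi_x+w_x),
\end{equation}
where the cavity field $w_x\in[-\Gamma,\Gamma]$ does not depend on $\xi_x$. This bound is the reason that no moments are needed.

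\begin{lemma}\label{conc}
Let $U,U_1,\dots,U_{2^\nu}$ be admissible functions of $n$ spins.

(a) $\E\bigl|F(U)-F(U)|_{h=0}\bigr|\le2ns$.

(b) For $u>0$ and either sign, $\PP\bigl(\pm(F(U)-\E F(U))\ge u\bigr)\le e^{-u^2/(16s^2n)}+e^{-u/(8\Gamma)}$.

(c) If all $\E F(U_i)$ are equal, then $\E F(\max_iU_i)\le\E F(U_1)+4s\sqrt{n\nu}+(4\Gamma+1/\beta)\nu$.
\end{lemma}

\begin{proof}
Since $\psi$ is $1$-Lipschitz, \eqref{cav} shows that replacing $\xi_x$ by $0$ changes $F$ by at most $2\min(|\xi_x|,\Gamma)$. This gives (a). It also shows that the martingale differences obtained by revealing the fields one at a time are bounded by $4\Gamma$ and have conditional variance at most $4s^2$. From $e^z\le1+z+z^2$ for $|z|\le1$ we get
\[
\E e^{v(F-\E F)}\le e^{4v^2s^2n}\qquad(|v|\le1/(4\Gamma)).
\]
Markov's inequality with $|v|=\min\{u/(8s^2n),1/(4\Gamma)\}$ gives (b). For (c), we have $F(\max_iU_i)\le\max_iF(U_i)+\nu/\beta$, and Jensen's inequality gives $\E\max_iF(U_i)\le\E F(U_1)+\nu/v+4vs^2n$. Take $v=\min\{\sqrt{\nu/n}/(2s),1/(4\Gamma)\}$. (When $s=0$, we read $1/s=\infty$.)
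\end{proof}

The next lemma is a version of Griffiths' comparison of the two order parameters \cite{Gr}.

\begin{lemma}\label{dom}
We have $\limsup_Nf_N\le M^2$. In the infinite-volume plus state, $\limsup_pm_{B_p}\le M$ and $\limsup_pm_{B_p'}\le M$ almost surely.
\end{lemma}

\begin{proof}
Fix a block $B$ of level $k$. In each measure concerned, the law of $\sigma_B$ given all other spins lies stochastically between $\av\cdot_B^-$ and $\av\cdot_B^+$. This needs checking only for $H_N$ with $N>k$. There the density with respect to $\av\cdot_B^+$ is proportional to $\exp\beta[(t-T_k)S_B-J_{N+1}S_B^2/2]$, with $t\le T_k-J_{N+1}(2^N-2^k)$. It is nonincreasing in $S_B\in[-2^k,2^k]$, so FKG applies. The lower bound is symmetric.

Sampling the blocks one after another, we see that the measure lies between the products of the $\av\cdot_B^-$ and of the $\av\cdot_B^+$. After averaging over the fields, the block magnetizations in these products are i.i.d.\ with means $\mp\E\av{m_{B_k}}^+_{B_k}$. Apply the law of large numbers, and then let $k\to\infty$, so that these means tend to $\mp M$.
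\end{proof}

\subsection{Existence of order}

The next two lemmas hold for any hierarchical pair couplings $J_d\ge0$, with $T_r=\sum_{d>r}2^{d-1}J_d\le\Gamma$ and $K_r=2^rT_r$. Fix $0<\eps<1$. Let $U_r=\sum_{x<y\in B_r}J_{xy}\sigma_x\sigma_y$, and write $S=S_{B_r}$ and $n=2^r$. For $k<r$, define
\[
t_r=\eps T_r,\qquad u_r=\E\av{m_{B_r}}_{U_r+t_rS},\qquad g_{k,r}=\E\av{m_{B_k}^2}_{U_r}.
\]
The error terms will be
\begin{align*}
e_k&=4s2^{-k/2}+(4\Gamma+1/\beta)2^{-k},\\
\delta_r&=2e^{-\eps^4K_r^2/(64s^22^r)}+2e^{-\eps^2K_r/(16\Gamma)}+e^{-\beta\eps^2K_r/2}.
\end{align*}

\begin{lemma}\label{step}
Let $k<r$ and $\Delta=T_k-T_r>0$.

(a) $g_{k,r}\ge u_k^2-2\eps T_k/\Delta$. If $k=r-1$, the same lower bound holds for $\E\av{m_{B_r}^2}_{U_r}$.

(b) $\E[F(U_r+t_rS)-F(U_r)]\ge n(t_rg_{k,r}-e_k)$.

(c) If $\E[F(U_r+t_rS)-F(U_r)]\ge4\eps t_rn$, then $u_r\ge u_{r-1}-2\delta_r$.
\end{lemma}

\begin{proof}
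Write $U_r=U^0+W$, where $U^0$ contains the pairs inside blocks of level $k$, and
$W=\sum_{B<B'}J_{BB'}S_BS_{B'}$ is the interaction between these blocks. Since $\sum_{B'\ne B}2^kJ_{BB'}=\Delta$ and $2S_BS_{B'}\le S_B^2+S_{B'}^2$,
\begin{equation}\label{W}
\E\av W_{U_r}\le n\Delta g_{k,r}/2 .
\end{equation}

(a) Applying \eqref{GB} twice gives
\[
\av W_{U_r}\ge F(U_r)-F(U^0)\ge F(U^0+t_kS)-F(U^0)+\av{W-t_kS}_{U^0+t_kS}.
\]
By \eqref{GB} and symmetry, $\E[F(U^0+t_kS)-F(U^0)]\ge t_k\E\av S_{U^0}=0$. Under $U^0+t_kS$ the blocks are independent and have independent fields, so $\E\av W=n\Delta u_k^2/2$ there. Thus $\E\av W_{U_r}\ge n\Delta u_k^2/2-nt_k$, and \eqref{W} gives the first claim. If $k=r-1$, use $W\le n\Delta m_{B_r}^2/2$ in place of \eqref{W}.

(b) Compose $U_r+t_rS$ with the reversal of an arbitrary subset of the $\nu=2^{r-k}$ blocks. This gives $2^\nu$ admissible functions, whose free energies have the same law because the fields are symmetric. Reversing the blocks with $S_B<0$ preserves $U^0$ and does not decrease $W$. The maximum of these functions is therefore at least $U_r+t_r\sum_B|S_B|$. Lemma \ref{conc}(c), \eqref{GB} and $|m_B|\ge m_B^2$ give
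\[
\E F(U_r+t_rS)+ne_k\ge\E F\Bigl(U_r+t_r\sum_B|S_B|\Bigr)\ge\E F(U_r)+nt_rg_{k,r}.
\]

(c) Put $t=t_r$ and $F(v,v')=F(U_r+vS_{B_{r-1}}+v'S_{B'_{r-1}})$, and let $X=F(t,t)-F(t,0)$. By FKG, $\partial_{v'}F$ increases with $v$, so $X\ge F(0,t)-F(0,0)$. Since $\E F(0,t)=\E F(t,0)$, it follows that
\[
2\E X\ge\E[F(t,t)-F(0,0)]\ge4\eps tn .
\]
Let $\mathcal A=\{m_{B'_{r-1}}<\eps\}$. The exponential Markov inequality gives $\av{\mathbf 1_{\mathcal A}}_{U_r+tS}\le e^{\beta(\eps tn/2-X)}$. If $X<\eps tn$, one of the two free energies in $X$ deviates from its mean, in the unfavorable direction, by at least $\eps tn/2=\eps^2K_r/2$. Lemma \ref{conc}(b) therefore gives $\E\av{\mathbf 1_{\mathcal A}}_{U_r+tS}\le\delta_r$.

Now condition on the spins in $B'_{r-1}$. Outside $\mathcal A$, the block $B_{r-1}$ feels a uniform field of at least $t_r+\eps2^{r-1}J_r=t_{r-1}$. By FKG,
\[
\av{m_{B_{r-1}}}_{U_r+tS}\ge\av{m_{B_{r-1}}}_{U_{r-1}+t_{r-1}S_{B_{r-1}}}-2\av{\mathbf 1_{\mathcal A}}_{U_r+tS}.
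\]
Taking expectations proves (c).
\end{proof}

The losses in (a) and (b) need not be summable over the levels. They do not accumulate, because (a) and (b) serve only to verify the hypothesis of (c).

\begin{lemma}\label{iter}
Let $0<\mu\le1$, $\eps\le\mu^2/13$ and $r_0<N\le\infty$. Suppose that levels $k(r)<r$ are given for $r_0\le r<N$ such that
\begin{enumerate}
\item[(1)] $T_{k(r)}\ge2T_r>0$ and $e_{k(r)}\le\eps^2T_r$;
\item[(2)] $2\sum_{r_0<r<N}\delta_r\le\eps$;
\item[(3)] $g_{k(r),r}\ge\mu$ whenever $k(r)<r_0$.
\end{enumerate}
Then $u_r\ge\mu-2\eps$ for $r_0\le r<N$.
\end{lemma}

\begin{proof}
By Lemma \ref{step}(b) and (1),
\begin{equation}\label{slope}
\E[F(U_r+t_rS)-F(U_r)]\ge nt_r(g_{k(r),r}-\eps).
\end{equation}
We prove $u_r\ge\mu-\eps-2\sum_{r_0<i\le r}\delta_i$ by induction. For $r=r_0$ this follows from \eqref{slope}, \eqref{GB} and (3). Let $r>r_0$. If $k(r)<r_0$, then $g_{k(r),r}\ge\mu\ge5\eps$. Otherwise Lemma \ref{step}(a) and the induction hypothesis give
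\[
g_{k(r),r}\ge(\mu-2\eps)^2-4\eps\ge\mu^2-8\eps\ge5\eps .
\]
In both cases \eqref{slope} allows us to apply Lemma \ref{step}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fix $0<\mu<1$, $\eps\le\mu^2/13$, $R\ge2$ and $\beta_0>0$. Let $k(r)$ be the largest $k<r$ with $T_k\ge RT_r$. It is defined for large $r$ and tends to infinity. For $k=k(r)$ we have $T_{k+1}<RT_r$, so
\[
\frac{e_k}{T_r}\le R\,\frac{4\sqrt2\,s\,2^{(k+1)/2}+2(4\Gamma+1/\beta)}{K_{k+1}} .
\]
Condition \eqref{C} implies $K_p2^{-p/2}\to\infty$. Hence the right side tends to zero, uniformly in $h$ and $\beta\ge\beta_0$. Once $h$ is so small that $\eps^4\ge64cs^2$, the $\delta_r$ are bounded by a fixed summable sequence. We can thus fix $r_0$ such that (1) and (2) hold with $N=\infty$, for all small $h$ and all $\beta\ge\beta_0$. Condition (3) involves only finitely many $r$. Whenever it holds, FKG and $t_r\le T_r$ give
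\begin{equation}\label{out}
M\ge\liminf_ru_r\ge\mu-2\eps .
\end{equation}

At $h=0$, each $g_{k,r}$ tends to $1$ as $\beta\to\infty$, so (3) holds for large $\beta$. Since $\mu$ and $\eps$ are arbitrary, $M(\beta,0)\to1$.

Now let $\beta_c<\beta'<\beta_0\le\beta$. Put $M_0=M(\beta',0)$ and $\eta=1-\beta'/\beta_0$. Take $\mu<M_0^2$, and take $R$ so large that $4/(\eta(R-1))<M_0^2-\mu$. For $k=k(r)$, let $W$ and $\Delta\ge(R-1)T_r$ be as in Lemma \ref{step}. Consider $U_r-\eta W+T_rS$ at inverse temperature $\beta$ and $h=0$. Its couplings and fields are at least those of the plus measure at $\beta'$, so GKS gives $\av{\sigma_x\sigma_y}\ge M_0^2$. By \eqref{GB},
\[
\bigl[F(U_r+T_rS)-F(U_r-\eta W+T_rS)\bigr]_{h=0}\ge\eta n\Delta M_0^2/2 .
\]
Removing $T_rS$ changes each term by at most $nT_r$. Restoring the random field changes each expectation by at most $2ns$, by Lemma \ref{conc}(a). On the other hand, \eqref{GB} and \eqref{W} give $\E[F(U_r)-F(U_r-\eta W)]\le\eta n\Delta g_{k,r}/2$. Hence
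\begin{equation}\label{base}
g_{k,r}\ge M_0^2-\frac{4T_r+8s}{\eta\Delta}\ge M_0^2-\frac4{\eta(R-1)}-\frac{8s}{\eta\Delta}.
\end{equation}
So (3) holds for small $h$, uniformly in $\beta\ge\beta_0$. Letting $h\to0$, then $\eps\to0$ and $\mu\uparrow M_0^2$ in \eqref{out} proves \eqref{Mbound}.

For \eqref{mbound}, we apply the lemmas to the couplings $J_d^{(N)}=\max(J_d-J_{N+1},0)$ of $H_N$. By the extra hypothesis there is $c'>0$ such that
\[
T_r\ge T_r^{(N)}\ge2^{-r-1}b_{r+1}\ge c'T_r\qquad(r<N).
\]
Take also $R\ge2/c'$, and define $k(r)$ from the original $T_r$ as before. Then (1) and (2) hold for $J^{(N)}$, with $r_0$ and the range of $h$ independent of $N$. For each of the finitely many $r$ in (3), passing to $J^{(N)}$ changes the free energies above by at most $n^2J_{N+1}/2$ and does not increase $\Delta$. Thus \eqref{base} holds up to an error that vanishes as $N\to\infty$, uniformly in $\beta$ and $h$. For large $N$, Lemma \ref{iter} gives $u_{N-1}\ge\mu-2\eps$. Since $T_N^{(N)}=0$, Lemma \ref{step}(a) with $k=N-1$ and $r=N$ gives $f_N\ge(\mu-2\eps)^2-2\eps$. The same limits prove \eqref{mbound}.
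\end{proof}

\subsection{Absence of order}

Let $\PP_\theta$ be the law under which the $|\xi_x|$ keep their distribution and the signs are independently positive with probability $(1+\theta)/2$. For a function $G$ of the fields, put $\nabla_xG=G|_{\xi_x=|\xi_x|}-G|_{\xi_x=-|\xi_x|}$.

\begin{lemma}\label{tilt}
Let $G$ and $Y\ge0$ be bounded functions of $n$ fields, with $G$ odd. Let $a,y>0$ and $0<\theta_*\le1$. Suppose that
\[
\E_\theta\sum_x\nabla_xG\ge2an\,\E_\theta Y\quad(0\le\theta\le\theta_*),\qquad\E_{\theta_*}G\le a n y\theta_*/2 .
\]
Then $\PP(Y\le y)\ge\frac14e^{-n\theta_*^2}$.
\end{lemma}

\begin{proof}
We have $\E_0G=0$ and $\frac{d}{d\theta}\E_\theta G=\frac12\E_\theta\sum_x\nabla_xG$. Hence $\E_\theta Y\le y/2$ for some $\theta\le\theta_*$, and then $\PP_\theta(Y\le y)\ge1/2$. The density of $\PP_\theta$ with respect to $\PP$ has second moment at most $(1+\theta^2)^n$. The Cauchy--Schwarz inequality gives $1/4\le(1+\theta^2)^n\,\PP(Y\le y)$.
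\end{proof}

We also use the ergodic theorem: the averages over $B_p$ of a bounded, translation-covariant function of the fields converge almost surely to its mean. The same then holds over $B_p'$. On the hierarchical lattice, translation means digitwise addition modulo $2$, and the averages form a reverse martingale with an invariant, hence constant, limit.

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Lemma \ref{dom}, it suffices to deduce \eqref{C} from $h>0$ and $M>0$. Let $F^\pm_\Lambda$ denote $F$ with $\pm$ boundary condition, and put $G_\Lambda=F_\Lambda^+-F_\Lambda^-$. This is an odd function of the fields, and $|G_{B'_p}|\le2K_p$. For $\beta<\infty$,
\begin{equation}\label{infl}
\nabla_xG_\Lambda=\int_{-|\xi_x|}^{|\xi_x|}\bigl(\av{\sigma_x}^+_\Lambda-\av{\sigma_x}^-_\Lambda\bigr)\big|_{\xi_x=u}\,du .
\end{equation}
By FKG and \eqref{cav}, $\nabla_xG_\Lambda$ lies in $[0,4\Gamma]$ and decreases as $\Lambda$ grows. This remains true at $\beta=\infty$. Let $\rho_x$ be its limit as $\Lambda\uparrow V$, and let $\rho=\E\rho_x$.

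\emph{Step 1: $\rho>0$ implies \eqref{C}.} Let $n=2^p$ and $Y_p=n^{-1}\sum_{x\in B_p'}\nabla_xG_{B_p'}$. For large $p$, Lemma \ref{tilt} applies with $a=1/2$, $y=\rho/2$ and $\theta_*=16K_p/(n\rho)$. It gives
\[
\PP(Y_p\le\rho/2)\ge\tfrac14\exp\bigl(-256K_p^2/(\rho^22^p)\bigr).
\]
These events are independent, because the $B_p'$ are disjoint. Only finitely many of them occur, because $Y_p\ge n^{-1}\sum_{x\in B_p'}\rho_x\to\rho$ almost surely. The second Borel--Cantelli lemma yields \eqref{C}.

\emph{Step 2: $\rho>0$ for $\beta<\infty$.} Let $w^+\ge w^-$ be the two cavity fields at $x$. The integrand of \eqref{infl} is at most $\beta(w^+-w^-)$ for all $u$, and at least $\beta(w^+-w^-)/\cosh^2(2\beta\Gamma)$ for $|u|\le\Gamma$. Since $w^\pm$ are independent of $\xi_x$,
\begin{equation}\label{chiineq}
\E_\theta\nabla_xG_\Lambda\ge2\chi\,\E_\theta\bigl[\av{\sigma_x}_\Lambda^+-\av{\sigma_x}_\Lambda^-\bigr],
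\end{equation}
with $\chi$ as in \eqref{chi}. Taking $\theta=0$ and $\Lambda\uparrow V$ gives $\rho\ge4\chi M>0$.

\emph{Step 3: $\rho>0$ for $\beta=\infty$.} Choose $a>0$ with $\PP(|\xi_0|\ge a)>0$, and $q$ with $K_q<a2^{q-1}$. Let $\xi^\uparrow$ and $\xi^\downarrow$ be obtained from $\xi$ by making all signs in $B_q$ positive and negative, respectively. Imposing any signs on $B_q$ gives a law that is absolutely continuous with respect to $\PP$. If $\rho=0$, changing the signs one at a time therefore shows that
\begin{equation}\label{zero}
G_\Lambda(\xi^\uparrow)-G_\Lambda(\xi^\downarrow)\to0\quad\text{almost surely as }\Lambda\uparrow V .
\end{equation}

Let $\sigma^\Lambda$ be the largest ground state for the plus boundary condition and the field $\xi^\downarrow$. Let $\tau^\Lambda$ be the smallest ground state for the minus boundary condition and the field $\xi^\uparrow$. By ferromagnetic monotonicity they converge pointwise, say to $\sigma$ and $\tau$. The largest ground state dominates the zero-temperature average. So, by the ergodic theorem and absolute continuity, $\sigma$ has magnetization density at least $M$ almost surely. Likewise $\tau$ has density at most $-M$. Hence some site $y$ has $\sigma_y=1$ and $\tau_y=-1$.

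With positive probability, $|\xi_z|\ge a$ throughout $B_q$. On this event, compare $\tau^\Lambda$ with the configuration obtained by setting its spins in $B_q$ to $+1$. This shows that $\tau$ has at most $K_q/a<2^{q-1}$ minus spins in $B_q$. Similarly, $\sigma$ has fewer than $2^{q-1}$ plus spins there. Hence some site $x$ has $\sigma_x=-1$ and $\tau_x=1$.

Use $\sigma^\Lambda\vee\tau^\Lambda$ as a trial state for $F^+_\Lambda(\xi^\uparrow)$ and $\sigma^\Lambda\wedge\tau^\Lambda$ as a trial state for $F^-_\Lambda(\xi^\downarrow)$. Subtract $F^+_\Lambda(\xi^\downarrow)+F^-_\Lambda(\xi^\uparrow)$, which is attained by $\sigma^\Lambda$ and $\tau^\Lambda$. The net contribution of every site and of every pair is nonnegative, and for large $\Lambda$ the pair $\{x,y\}$ contributes $4J_{xy}$. Thus $G_\Lambda(\xi^\uparrow)-G_\Lambda(\xi^\downarrow)\ge4J_{xy}>0$, which contradicts \eqref{zero}.
\end{proof}

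\section{Proof of Theorem \ref{jump}}

We repeat Step 1 above with a boundary energy of order $M^2K_p$ in place of $K_p$. Assume $M>0$, and put $n=2^p$ and $t=\min(1,2M)T_p$. Let $U$ be the pair interaction inside $B_p'$, let $S=S_{B_p'}$, and set
\[
G=F(U+tS)-F(U-tS),\qquad Y_p=\av{m_{B_p'}}_{U+tS}-\av{m_{B_p'}}_{U-tS}\ge0 .
\]

In the infinite-volume plus state $\av\cdot^+$, the outside spins exert on $B'_p$ the uniform field
\[
\phi_p=2^pJ_{p+1}m_{B_p}+\sum_{q>p}2^qJ_{q+1}m_{B_q'} .
\]
The weights sum to $T_p$. By Lemma \ref{dom}, almost surely $\phi_p\le t$ for all large $p$. Conditioning on the outside spins and using FKG and the ergodic theorem, we obtain
\[
\av{m_{B_p'}}_{U+tS}\ge\av{m_{B'_p}}^+-2\av{\mathbf 1_{\{\phi_p>t\}}}^+\longrightarrow M\quad\text{almost surely}.
\]
By symmetry, $\liminf_pY_p\ge2M$ almost surely.

Fix $k$ with $\E\av{m_{B_k}}^+_{B_k}<2M$. By continuity, this inequality persists under $\PP_\theta$ for small $\theta$. For such $\theta$ and $p\ge k$, \eqref{GB} and FKG give
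\[
\E_\theta G\le2tn\,\E_\theta\av{m_{B_p'}}_{U+tS}\le2tn\,\E_\theta\av{m_{B_k}}^+_{B_k}\le8M^2K_p .
\]
The proof of \eqref{chiineq} applies unchanged to $U\pm tS$. So for large $p$ we may use Lemma \ref{tilt} with $a=\chi$, $y=M$ and $\theta_*=16MK_p/(n\chi)$, which tends to zero. It gives
\[
\PP(Y_p\le M)\ge\tfrac14\exp\bigl(-256M^2K_p^2/(\chi^22^p)\bigr).
\]
These events are independent and only finitely many occur, so the right side is summable. Since $K_p^2/2^p\le(\lambda+o(1))\log p$, this forces $256\lambda M^2\ge\chi^2$. \qed

\section{Proof of Theorem \ref{chain}}

The first assertion was proved in Section 3.3, so we assume \eqref{C}. The exterior of an interval no longer acts as a uniform field. Instead of using Lemma \ref{step}, we show that a small density of minus spins propagates from large scales to small ones. The combination of averaging and isoperimetry used for this is modeled on density estimates for nonlocal minimal surfaces \cite{CRS}.

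In this section, $c,C,c_1,c_2,C_1$ are positive constants depending only on $J$. Put $T(r)=\sum_{i\ge r}J(i)$ and $\kappa(L)=2\sum_{r=1}^LT(r)$. Then $\kappa(L)$ is the coupling of an interval of length $L$ to its complement, and $K_p=\kappa(2^p)$. By \eqref{reg},
\begin{equation}\label{kap}
\kappa(L)\asymp L^2J(L),\qquad c(\ell/L)^{2-\alpha_1}\le\kappa(\ell)/\kappa(L)\le C(\ell/L)^{2-\alpha_2}\quad(\ell\le L).
\end{equation}

We shall choose $\eps\le1/4$, an integer $j$, and $\eta>0$, in this order. At scale $L=2^p$, a \emph{cell} is a dyadic interval of length $\ell=\ell_p=\max(1,2^{-j}L)$. For a cell $B$, let $U_B$ be its internal pair interaction, and let $\Phi_B=\sum_{z\in B,\,y\notin B}J_{zy}\sigma_z$ be its plus boundary term. We call $B$ \emph{good} if
\[
F(U_B+\Phi_B)-F(U_B)\ge(1-\eta)\kappa(\ell).
\]
This depends only on the fields in $B$. We work in $\Lambda=B_N$ with free boundary condition.

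\begin{lemma}\label{var}
Let $I\subset\Lambda$ be a union of $\nu$ good cells, and fix the spins in $\Lambda\setminus I$. Let $W(\sigma_I)$ be the sum of $J_{zy}\sigma_z\sigma_y$ over the pairs in $\Lambda$ that meet $I$ and do not lie in one cell. Put $D=W(+)-W$, where $+$ is the all-plus configuration on $I$. Then the conditional Gibbs probability of $\{D\ge d\}$ is at most $e^{-\beta(d-2\eta\nu\kappa(\ell))}$.
\end{lemma}

\begin{proof}
Let $U^0=\sum_BU_B$ and $\Phi=\sum_B\Phi_B\le\nu\kappa(\ell)$, summed over the cells of $I$. By \eqref{GB} and goodness, $\av\Phi_{U^0+\Phi}\ge(1-\eta)\nu\kappa(\ell)$. Since $1-\sigma_z\sigma_y\le(1-\sigma_z)+(1-\sigma_y)$, we have $D\le\nu\kappa(\ell)-\Phi$. Thus $\av D_{U^0+\Phi}\le\eta\nu\kappa(\ell)$, and
\[
F(U^0+W)\ge F(U^0+\Phi)+\av{W-\Phi}_{U^0+\Phi}\ge F(U^0)+W(+)-2\eta\nu\kappa(\ell).
\]
The probability in question is at most $\exp\beta[F(U^0)+W(+)-d-F(U^0+W)]$.
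\end{proof}

Fix $x\in\Lambda$. Let $Q_p=\{y\in\Lambda:|y-x|<2^p\}$, and let $n_p$ be the number of minus spins in $Q_p$.

\begin{lemma}\label{dens}
There are $\eps,j,\eta_0,c_*>0$, depending only on $J$, such that the following holds for $\eta\le\eta_0$.

(a) Let $0\le p\le N-5$, and suppose that all cells of scale $2^p$ in $Q_{p+1}$ are good. Then the event
\[
\mathcal E_p=\{n_p>\eps2^p,\text{ and }n_q\le\eps2^q\text{ for all }q>p\}
\]
has Gibbs probability at most $2^je^{-c_*\beta K_p}$.

(b) Suppose that all cells of scale $2^N$ in $\Lambda$ are good. Then the Gibbs probability that both signs occur more than $\eps2^{N-4}$ times is at most $e^{-c_*\beta K_N}$.
\end{lemma}

\begin{proof}
Given $\eps$, use \eqref{kap} to choose $j$ with $2^{-j}\le\eps$ and $\kappa(2^{p-j})\le\eps\kappa(2^p)$ for all $p\ge j$.

(a) Let $L=2^p$. For $0\le i<L/\ell$, let $I_i$ be the union of the cells in $\Lambda$ that meet $[x-L-i\ell,x+L+i\ell]$. Then $Q_p\subset I_i\subset Q_{p+1}$, and $I_i$ has at most $2^{j+2}$ cells. Put
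\[
X_i=\sum_{z\in I_i}\ \sum_{y\in\Lambda\setminus I_i:\ \sigma_y=-1}J_{zy}.
\]
On $\mathcal E_p$, we bound the average of $X_i$ over $i$ by splitting the sites $y$ into three classes.
\begin{itemize}
\item Sites outside $Q_{p+2}$ contribute at most $C\sum_{q\ge p+3}\eps2^qLJ(2^q)\le C\eps\kappa(L)$.
\item Sites at distance less than $\ell$ from $I_i$ exist only if $\ell>1$. They contribute at most $\kappa(\ell)\le\eps\kappa(L)$.
\item Any other minus site $y\in Q_{p+2}$ contributes at most $T(\operatorname{dist}(y,I_i))$. As $i$ varies, these distances lie in $[\ell,4L]$ and are spaced by $\ell$. The average contribution of $y$ is thus at most $(\ell/L)\sum_{1\le k\le4L/\ell}T(k\ell)\le C\kappa(L)/L$. There are at most $4\eps L$ such sites.
\end{itemize}
Hence some $i$ satisfies $X_i\le C_1\eps\kappa(L)$, with $C_1$ independent of $\eps$ and $j$.

For this $i$, let $A$ be the set of minus sites in $I_i$. Then $\eps L<|A|<4L$ and $|A|\ge\ell$. Since $|\Lambda|\ge32L$, each $z\in A$ has at least $2|A|$ sites $y\in\Lambda$ with $|A|\le|y-z|<3|A|$. None of them lies in the cell of $z$, and at least $|A|$ of them lie outside $A$. Therefore, for $I=I_i$,
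\[
D\ge c|A|^2J(|A|)-4X_i\ge(c_1\eps^{2-\alpha_1}-4C_1\eps)\kappa(L).
\]
As $2-\alpha_1<1$, we can fix $\eps$ so small that the right side is at least $\eps\kappa(L)$. Lemma \ref{var} is uniform in the outside spins. If $2^{j+3}\eta_0\le\eps/2$ and $c_*\le\eps/2$, a union bound over the at most $2^j$ values of $i$ proves (a).

(b) Take $I=\Lambda$ and $L=2^N$. Each minority spin has at least $L/4$ opposite spins in other cells, because $\ell=1$ or $\ell\le L/4$. On the event in question, $D\ge c\eps L^2J(L)\ge c_2\eps\kappa(L)$. Apply Lemma \ref{var}, decreasing $\eta_0$ and $c_*$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
Fix $\eta\le\eta_0$. Let $\varsigma$ be the sign of $S_{B_N}$, with $\varsigma=1$ in case of a tie. For small $h$ and large $\beta$, we prove by induction on $N$ that
\begin{equation}\label{ind}
\E\av{\mathbf 1_{\{\sigma_x\ne\varsigma\}}}_N\le\eta/8\qquad\text{for all }x\in B_N .
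\end{equation}
The case $N=0$ is trivial. For $N\ge1$, all cells in Lemma \ref{dens} have length $\ell<2^N$. The induction hypothesis therefore gives $\E\av{|\Phi_B|}_{U_B}\ge(1-\eta/4)\kappa(\ell)$. By Lemma \ref{conc}(c) for $U_B\pm\Phi_B$, and by \eqref{GB},
\[
\E[F(U_B+\Phi_B)-F(U_B)]\ge(1-\eta/4)\kappa(\ell)-4s\sqrt\ell-4\Gamma-1/\beta .
\]
By \eqref{C}, there is $\ell_*$ such that this is at least $(1-\eta/2)\kappa(\ell)$ for $\ell\ge\ell_*$, $\beta\ge1$ and all $h$. For such $\ell$, Lemma \ref{conc}(b) bounds the probability that $B$ is not good by
\[
\pi(\ell)=2e^{-\eta^2\kappa(\ell)^2/(256s^2\ell)}+2e^{-\eta\kappa(\ell)/(32\Gamma)} .
\]
For $\ell<\ell_*$, let $\pi(\ell)$ denote that probability itself. It tends to zero as $(1/\beta,h)\to(0,0)$, by Lemma \ref{conc}(a) and because at $h=0$ the free-energy difference tends to $\kappa(\ell)$.

Suppose that $\sigma_x\ne\varsigma$ and that the event in Lemma \ref{dens}(b) does not occur. If $\varsigma=1$, then $n_0=1>\eps$, while $n_q\le\eps2^q$ for $q\ge N-4$. So $\mathcal E_p$ occurs for some $p\le N-5$. The case $\varsigma=-1$ is symmetric. Consequently,
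\[
\E\av{\mathbf 1_{\{\sigma_x\ne\varsigma\}}}_N\le2^{j+3}\sum_{p\ge0}\bigl(\pi(\ell_p)+e^{-c_*\beta K_p}\bigr).
\]
The right side does not depend on $N$. By \eqref{C} and dominated convergence, it tends to zero as $(1/\beta,h)\to(0,0)$. Once it is at most $\eta/8$, the induction closes.

From \eqref{ind} we get $\E\av{|m_{B_N}|}_N\ge1-\eta/4$, so $f_N\ge(1-\eta/4)^2$ for all $N$. This bound passes to $\beta=\infty$. Since $M^2\ge m^2$ by Lemma \ref{dom} and $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Discussions}

Condition \eqref{C} is an almost-sure form of the Imry--Ma argument. It is not enough that the boundary energy $K_p$ exceed the typical field $2^{p/2}$ by a diverging factor. Each spin belongs to infinitely many blocks, and the probabilities that these blocks are overturned must be summable. This produces the factor $(\log\log r)^{1/2}$, as in the law of the iterated logarithm. Heavy tails do not move the threshold, because a very large field can do no more than freeze one spin.

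On the hierarchical lattice, Theorem \ref{main} settles the existence of order for all ferromagnetic couplings and all symmetric field laws. Our result for the chain is less complete. It assumes \eqref{reg}, and it gives order only at sufficiently low temperature. We have not proved that order in the chain persists up to the pure critical temperature, or that the borderline chain has a magnetization jump.

\end{document}
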